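\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\wick}[1]{{:}#1{:}}

\title{Topological recursion for arbitrary multi-matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a recursion which computes the correlators of every topology, in any formal single-trace model of several hermitian matrices, from the planar one-trace moments alone. It needs neither the potential nor a spectral curve, and it answers a question of Jafferis, Kolchmeyer, Mukhametzhanov and Sonner. As an application we prove chord rules in all genera for the matrix model of double-scaled SYK with matter. In particular, Okuyama's discrete Weil--Petersson volumes count filling systems of arcs and curves by their crossings.
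\end{abstract}

\section{Introduction}

Let
\begin{equation}\label{model}
\big\langle \Tr a_1\cdots \Tr a_n\big\rangle_c=\sum_{g\ge0}N^{2-2g-n}\,W_{g,n}(a_1,\dots,a_n)
\end{equation}
be the connected correlators of $d$ hermitian $N\times N$ matrices $X_1,\dots,X_d$ with weight $\exp(-N\Tr(\frac12\sum_iX_i^2-U))$. The integral is formal. The $a_i$ belong to the algebra $\cA$ of power series in finitely many couplings whose coefficients are noncommutative polynomials. The interaction $U$ is any element of $\m\cA$, where $\m$ is the ideal generated by the couplings.

For one matrix, the topological recursion \cite{E04,EO} computes all the $W_{g,n}$ from the disc amplitude $\tau=W_{0,1}$. It extends to special models which reduce to eigenvalues, such as two matrices coupled through $\Tr X_1X_2$ \cite{EO,EO2} and chains of matrices \cite{EP}. For general $U$ no spectral curve is available. The loop equations still determine the $W_{g,n}$, but only through the inverse of an operator built from $U$ \cite{GMS2,MS}.

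Jafferis, Kolchmeyer, Mukhametzhanov and Sonner \cite{JKMS} met this difficulty in JT gravity with matter, where $\tau$ is known and the potential is not. For any two-matrix model they computed from $\tau$ the cylinder amplitudes in which each trace contains the second matrix at most once. They conjectured that all topologies can be obtained from the disc, and left open the problem of finding a general recursion. We solve this problem for any number of matrices and arbitrary traces.

\medskip

The recursion has one algebraic and one topological ingredient. For $\ell\ge0$, let $H_\ell=(\tau(uv))_{u,v}$ be the Hankel matrix indexed by the words of length at most $\ell$. It is invertible (see Section \ref{sec:fill}). Its inverse defines the noncommutative Christoffel--Darboux kernel (cf.\ \cite{BMV})
\begin{equation}\label{kernel}
K_\ell=\sum_{|u|,|v|\le\ell}(H_\ell^{-1})_{uv}\;u\otimes v=\sum_\mu e_\mu\otimes e^\mu .
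\end{equation}

Let $\Sigma$ be the compact connected oriented surface of genus $g$ with $n$ boundary circles and one base point on each. An \emph{arc} is an isotopy class of embedded paths between base points, possibly equal, which is not homotopic into $\partial\Sigma$ with its ends fixed. An \emph{arc system} is a nonempty set of arcs which can be drawn disjoint except at their ends. The set $\mathfrak A_{g,n}$ of arc systems modulo homeomorphisms fixing $\partial\Sigma$ pointwise is finite.

Given an arc system $A$, write $a_i$ along the $i$-th circle, starting from its base point. Cut $\Sigma$ along $A$, and write $e_\mu$ and $e^\mu$ on the two banks of each arc. Every boundary circle of every piece now carries a cyclic product. Evaluate $W_{g',n'}$ on each piece of type $(g',n')$, multiply, and sum over the indices $\mu$. Call the result $W[A,\ell]$.

\begin{theorem}\label{main}
Let $n\ge1$ and $(g,n)\ne(0,1)$. For every interaction $U$ and every $\ell\ge0$,
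\begin{equation}\label{rec}
W^{(\ell)}_{g,n}(a_1,\dots,a_n):=\sum_{A\in\mathfrak A_{g,n}}(-1)^{|A|-1}\,W[A,\ell]
\end{equation}
is the sum of those Feynman graphs of $W_{g,n}(a_1,\dots,a_n)$ on which some arc, drawn away from the interaction vertices, crosses at most $\ell$ propagators. Consequently
\begin{equation}\label{limit}
W_{g,n}(a_1,\dots,a_n)=\lim_{\ell\to\infty}\ \sum_{A\in\mathfrak A_{g,n}}(-1)^{|A|-1}\,W[A,\ell],
\end{equation}
and each coefficient in the couplings is reached at a finite $\ell$. All pieces on the right have $2g'-2+n'<2g-2+n$.
\end{theorem}

\begin{corollary}
Every correlator is an iterated limit of explicit rational functions of the planar moments $\tau(w)$. These functions do not depend on $U$.
\end{corollary}

Our second theorem concerns a model defined by its disc amplitude. Take as couplings the variables $q_{ij}=q_{ji}$, call $i$ the \emph{colour} of $X_i$, and put
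\begin{equation}\label{tauq}
\tau_q(w)=\sum_{\text{pairings}}\ \prod_{\text{crossings}}q_{ij}.
\end{equation}
The sum is over pairings of the letters of $w$ which respect colours, and $i,j$ are the colours of two crossing pairs. This is the mixed $q$-Gaussian law \cite{BS}, and it is the chord rule of the double-scaled SYK model \cite{BINT}. For $d=2$, the matrix model with this disc amplitude is the $q$-deformed model of \cite{JKMS}, read as a formal series. Chord descriptions have been developed for the disc \cite{BINT,Budd} and for trumpets and cylinders \cite{JKMS,Bec}. With matter, the pair of pants and the handle are left open in \cite[\S9.3]{JKMS} and \cite{Bec}.

A chord diagram on $\Sigma$ consists of geodesics pairing the letters, together with closed geodesics (Definition \ref{def:chord}). It \emph{fills} if it cuts $\Sigma$ into discs.

\begin{theorem}\label{chords}
There is an interaction $U$, unique up to constants and commutators, with $W_{0,1}=\tau_q$. For this model, for all $g\ge0$, $n\ge1$ and all words $w_1,\dots,w_n$,
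\begin{equation}
W_{g,n}(w_1,\dots,w_n)=\sum_{D}\ \prod_{\text{\rm crossings of }D}q_{ij},
\end{equation}
where $D$ runs over the filling chord diagrams on $\Sigma$ modulo homeomorphisms fixing the boundary. In particular all the coefficients are nonnegative integers.
\end{theorem}

The proofs occupy Section 2 and go as follows.
\begin{itemize}
\item We define amplitudes by counting chord diagrams, and show that they are glued along arcs by the kernel $K_\ell$.
\item The arcs crossing a given diagram at most $\ell$ times span a contractible complex, if there are any. Its Euler characteristic gives \eqref{rec} for chord amplitudes, also in the presence of extra holes without base points.
\item At $q=0$, chord diagrams are Wick pairings. We place $U$ on the extra holes and sum over their number, which gives Theorem \ref{main}.
\item The two sides of Theorem \ref{chords} then satisfy the same recursion and have the same disc amplitude.
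\end{itemize}
In Section 3 we write out the cylinder and the torus, and treat two specialisations: the double trumpet with matter, and Okuyama's discrete volumes \cite{Oku}.

\section{Proof of the theorems}

\subsection{Chord diagrams}

Let $S$ be a compact connected oriented surface with nonempty boundary, $\pi$ its fundamental group, and $\Gamma(S)$ its mapping class group relative to the boundary. Give $S$ a hyperbolic metric with strictly convex boundary. We represent homotopy classes of paths (always with fixed ends) and of noncontractible closed curves by geodesics.

The universal cover $\tilde S$ compactifies to a closed disc. Two lifted geodesics cross exactly when their four ends are distinct and linked. A \emph{crossing} is a $\pi$-orbit of unordered pairs of crossing lifts. A finite family $F$ of closed curves and of paths with ends on $\partial S$ \emph{fills} if every noncontractible closed curve crosses it. Equivalently, $F$ cuts $S$ into discs. We recall a standard fact.

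\begin{lemma}\label{stab}
If $F$ fills, its stabiliser in $\Gamma(S)$ is trivial. Otherwise there is a multitwist of infinite order, supported away from $F$, which commutes with the stabiliser.
\end{lemma}

\begin{proof}
Suppose that $F$ fills. Lift an element of the stabiliser so that it fixes one component of $\partial\tilde S$ pointwise. This lift preserves the cyclic order of the ends of all lifted geodesics. The lifts of $F$ crossing a given lift $x$ are ordered by their ends like a finite set or like $\mathbb Z$. So if $x$ is fixed, they are all fixed as soon as $x$ is a path or one of them is fixed. Moreover, a boundary component with a fixed point is fixed pointwise, together with the lifts ending on it. The union of the lifts and of $\partial\tilde S$ is connected, so all of $\partial \tilde S$ is fixed. The mapping class thus preserves all homotopy classes of paths between boundary points, and it is trivial.

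If $F$ does not fill, consider the subsurface filled by $F\cup\partial S$, which is canonical up to isotopy. Take the product of the right Dehn twists about the curves of its frontier.
\end{proof}

Write a word along each boundary circle of $S$, its letters being distinct points.

\begin{definition}\label{def:chord}
A \emph{chord diagram} $D$ consists of:
\begin{itemize}
\item a pairing of the letters which respects colours, with a homotopy class of paths joining each pair;
\item for finitely many primitive homotopy classes of unoriented closed curves, a finite family of coloured parallel copies, ordered from one side of the curve to the other.
\end{itemize}
These paths and curves are the \emph{chords}, and they need not be simple. Primitive means noncontractible and not a proper power. The weight $q^D$ is the product of the $q_{ij}$ over all crossings. If $S$ has type $(g,n)$, we set
\[
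Z_{g,n}(w_1,\dots,w_n)=\sum_{\{D\text{ filling}\}/\Gamma(S)}q^D .
\]
\end{definition}

A filling diagram with $k$ crossings gives a cell decomposition of $S$ with a bounded number of cells. Hence there are finitely many orbits for each $k$, and $Z_{g,n}$ is a power series. It is cyclic in each word, and we extend it multilinearly. Clearly $Z_{0,1}=\tau_q$.

A filling diagram without crossings has no closed chord. Its orbit is the same thing as a connected Wick pairing of genus $g$. Thus
\begin{equation}\label{gauss}
Z_{g,n}|_{q=0}=G_{g,n},
\end{equation}
where $G_{g,n}$ denotes the correlators \eqref{model} for $U=0$.

Define the \emph{Wick words} $\wick w$ by induction on the length:
\[
w=\sum_p q^p\,\wick{w\setminus p}\,.
\]
Here $p$ runs over the partial pairings of $w$ which respect colours, and $w\setminus p$ is the word of unpaired letters. The weight $q^p$ has a factor $q_{ij}$ for every two linked pairs, and for every pair and unpaired letter between its ends.

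Suppose that $w$ is written along an interval of $\partial S$. The chords homotopic into that interval form such a pairing $p$. Deleting them divides the weight by $q^p$ and does not affect filling. By induction on the length we obtain:
\begin{itemize}
\item[(W)] Inserting $\wick w$ along a boundary interval counts the diagrams with $w$ on that interval and no chord homotopic into it.
\end{itemize}

Write $\bar v$ for the reversal of $v$. By (W), $P(u,v)=\tau_q(\wick u\,\wick{\bar v})$ vanishes unless $|u|=|v|$. In that case it is the sum over colour-preserving bijections from the letters of $u$ to those of $v$, with a factor $q_{ij}$ for each inversion. So $P$ is symmetric and equals the identity at $q=0$. The Hankel matrices of $\tau_q$ are therefore invertible, and its kernel is
\begin{equation}\label{Kwick}
K_\ell=\sum_{|u|=|v|\le\ell}P^{-1}(u,v)\ \wick u\otimes\wick{\bar v}\,.
\end{equation}

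We need a labelled form of $P^{-1}$. For two linear orders $\sigma,\sigma'$ of a finite coloured set, let $Q(\sigma,\sigma')$ be the product of the $q_{ij}$ over the pairs which they order differently. This is Varchenko's matrix \cite{Var}. Let $w(\sigma)$ be the word of colours, and let $J(\sigma,v)=\delta_{w(\sigma),v}$. Then $QJ=JP$, so $Q^{-1}J=JP^{-1}$, that is,
\begin{equation}\label{PQ}
P^{-1}(w(\sigma),v)=\sum_{\sigma':\,w(\sigma')=v}Q^{-1}(\sigma,\sigma').
\end{equation}

\subsection{Cutting along an arc system}

From now on $\Sigma$ is not a disc, and $S$ is $\Sigma$ with $m\ge0$ labelled open discs removed. These \emph{holes} carry words but no base points. A path in $S$ between base points is \emph{essential} if, viewed in $\Sigma$, it is not homotopic into $\partial\Sigma$. Inessential paths are closed under inversion and concatenation. The arcs of $S$ are the isotopy classes in $S$ of embedded essential paths.

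For an arc system $A$ on $S$, define $Z[A,\ell]$ as in the introduction, using the amplitudes $Z$ and the kernel \eqref{Kwick}. Let $S_A$ be the cut surface and $\Gamma_A\subset\Gamma(S)$ the stabiliser of $A$. The ends of the arcs are linearly ordered at each base point, so $\Gamma_A$ fixes every arc with its orientation. It is the product of the mapping class groups of the pieces of $S_A$.

\begin{proposition}\label{glue}
We have $Z[A,\ell]=\sum_Dq^D$. The sum is over the $\Gamma_A$-orbits of chord diagrams $D$ on $S$ such that $D\cup A$ fills and every arc of $A$ crosses $D$ at most $\ell$ times.
\end{proposition}

At $q=0$, which is all that Theorem \ref{main} needs, this says that a system of disjoint curves is recovered from its pieces by joining their ends in order. For general $q$ we treat one homotopy class at a time.

Let $\gamma$ be a finite family of coloured paths pairing the letters and of coloured noncontractible closed curves. The closed curves need not be primitive or distinct. Each member has a unique reduced itinerary through $A$. Let $Y_\alpha$ be the set of passages of $\gamma$ through $\alpha\in A$, and let $Q_\alpha$ be its Varchenko matrix. Choose two linear orders $\sigma^\pm_\alpha$ on each $Y_\alpha$. Cut $\gamma$, and place the ends in these orders on the two banks, both read in the same direction along $\alpha$. This gives a family $\gamma(\sigma)$ on $S_A$.

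\begin{lemma}\label{network}
If all the closed curves of $\gamma$ which cross $A$ are primitive, and $m_c$ of them lie in the class $c$, then
\begin{equation}\label{net}
\sum_\sigma q^{\gamma(\sigma)}\prod_{\alpha\in A}Q_\alpha^{-1}(\sigma_\alpha^+,\sigma_\alpha^-)=q^\gamma\prod_c m_c!\,.
\end{equation}
Otherwise the left side is zero.
\end{lemma}

\begin{proof}
The lifts of $A$ cut $\tilde S$ into tiles. These are the vertices of a tree, whose edges are the lifted arcs. A \emph{segment} is a finite unoriented geodesic of this tree with at least one edge. The group $\pi$ is torsion free and acts freely on the edges, hence on the segments. A \emph{line} is a lift of a member of $\gamma$, and it follows a geodesic of the tree. The $r$-th power of a primitive curve gives $r$ lines along each of its axes.

Let $Y_s$ be the finite set of lines running through the segment $s$. An \emph{arrangement} of a subset of $Y_s$ is an order from left to right, for an observer moving along $s$. Reversing the direction of motion reverses the order.

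\emph{Pairs of lines.} Two lines with no common edge share at most one tile, and they cross in it if and only if they cross in $\tilde S$. Such pairs give the same factor on both sides of \eqref{net}, and we omit it.

Suppose that the common part of $x$ and $y$ is a segment. At each end they leave the last common tile through different exits, which are lifted arcs or letters. The order of these exits defines an arrangement of $\{x,y\}$. Call these two \emph{end arrangements} $\varepsilon$ and $\varepsilon'$. The lines cross in $\tilde S$ if and only if $\varepsilon\ne\varepsilon'$. In each common tile we read two arrangements: either both come from $\sigma$, or one comes from $\sigma$ and the other is an end arrangement. The pieces of $x$ and $y$ in $\gamma(\sigma)$ cross in that tile if and only if the two arrangements differ.

There are finitely many orbits of oriented edges equipped with an ordered pair of lines through them. So there is a $k_0$ such that two lines with $k_0$ common edges are invariant under a common translation, and have the same axis. Such lines do not cross in $\tilde S$, and the rule in each tile is the same as above.

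\emph{A sequence of networks.} For lines $x,y$ of colours $i,j$ with a common edge, let $E_{xy}$ be the free module on their two arrangements. Give it the symmetric form $\langle\varepsilon,\varepsilon\rangle=1$ and $\langle\varepsilon,\varepsilon'\rangle=q_{ij}$ for $\varepsilon\neq\varepsilon'$. Put
\[
E_s=\bigotimes_{\{x,y\}\subset Y_s}E_{xy}.
\]
The arrangements of $Y_s$ are among the basis vectors of $E_s$. They span a submodule $L_s$ whose Gram matrix is Varchenko's. Let $\Pi_s\in L_s\otimes L_s$ be the inverse Gram matrix. As an operator on $E_s$, it is the orthogonal projection onto $L_s$.

For $k\ge1$ define a scalar $\mathcal N_k$ as follows. Take one tensor $\Pi_s$ for each orbit of segments with $k$ edges and $Y_s\neq\emptyset$. It has one leg for each end of $s$ and each pair in $Y_s$.
\begin{itemize}
\item If the pair continues beyond that end through a common edge, join the leg to the corresponding leg of the segment shifted by one edge.
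\item Otherwise contract the leg with the end arrangement of the pair.
\item Multiply by $\langle\varepsilon,\varepsilon'\rangle$ for each orbit of pairs having between $1$ and $k-1$ common edges.
\end{itemize}
By the discussion of pairs, $\mathcal N_1$ is the left side of \eqref{net}. We claim that $\mathcal N_k=\mathcal N_{k+1}$.

Let $t$ be a segment with $k+1$ edges, and let $s,s'$ be its two subsegments with $k$ edges. An arrangement of $Y_s$ restricts to an arrangement of $Y_t$. So we may insert $\Pi_t$ on the wires between $\Pi_s$ and $\Pi_{s'}$ without changing the value. Do this for every orbit of $t$.

Now look at one end of $s$. The exits divide $Y_s$ into blocks, ordered from left to right. Each block is either some $Y_t$ or a single line ending at a letter. Inside a block $Y_t$, the legs of $\Pi_s$ meet $\Pi_t$, which is a combination of arrangements of that block. Between different blocks they meet the order of the blocks. Together these form arrangements of $Y_s$. Hence $\Pi_s$ is applied to a vector of $L_s$, and may be replaced by the identity. Removing the $\Pi_s$ one after another leaves exactly $\mathcal N_{k+1}$.

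\emph{Large $k$.} For $k\ge k_0$, the pairs with a finite common part contribute their factors in $q^\gamma$. What remains is one cycle of projections for each primitive class $c$ which has at least two lines along its axis. Its value is the trace of the deck transformation $c$ on the span of the arrangements of these lines, that is, the number of arrangements fixed by $c$. If all the curves concerned are primitive, then $c$ fixes each line, and this number is $m_c!$. Otherwise $c$ permutes the lines nontrivially, and fixes no arrangement.
\end{proof}

The survival of primitive curves alone is similar to the role of primitive necklaces in the bijection of Gessel and Reutenauer \cite{GR}.

\begin{proof}[Proof of Proposition \ref{glue}]
By (W), \eqref{Kwick} and \eqref{PQ}, $Z[A,\ell]$ is a sum over the $\Gamma_A$-orbits of the following data:
\begin{itemize}
\item a diagram $D'$ filling each piece of $S_A$, with at most $\ell$ letters on each bank and no chord homotopic into a bank;
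\item for each $\alpha\in A$, a colour-preserving bijection between the letters of its two banks.
\end{itemize}
The weight is $q^{D'}\prod_\alpha Q_\alpha^{-1}(\sigma^+_\alpha,\sigma^-_\alpha)$, where $\sigma_\alpha^\pm$ are the orders on the two banks. This sum is finite at each order in $q$.

Joining the ends by the bijections gives a family $\gamma$ on $S$, whose itineraries are already reduced. In $\gamma$ we remember the order of the closed chords of $D'$, but put no order on the closed curves created by joining. Now $D'$ fills if and only if $\gamma\cup A$ does, and in that case $\gamma$ has trivial stabiliser in $\Gamma_A$ by Lemma \ref{stab}. We may thus sum first over the data giving a fixed $\gamma$, and then over the orbits of $\gamma$.

Let $\Aut\gamma$ be the group which permutes the closed curves crossing $A$ of equal class and colour, and rotates the nonprimitive ones. It acts freely on the choices of $\sigma$, and its orbits are the data giving $\gamma$. So $\gamma$ contributes the left side of \eqref{net} divided by $|\Aut\gamma|$. This vanishes unless all closed curves are primitive. In that case $\prod_cm_c!/|\Aut\gamma|$ counts the ways of ordering the colours in each class, which is the number of chord diagrams with underlying family $\gamma$.
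\end{proof}

\subsection{The complex of short arcs}

Let $D$ be a chord diagram on $S$, filling or not. For a path $\alpha$ between base points, let $|\alpha|$ be its number of crossings with $D$. Let $\cK_\ell(D)$ be the simplicial complex of the arc systems whose arcs all have $|\alpha|\le\ell$. The full arc complex is contractible by a theorem of Harer \cite{Har}. We adapt Hatcher's surgery proof \cite{Hat} so that it respects the bound.

\begin{lemma}\label{contract}
If some essential path $\alpha$ has $|\alpha|\le\ell$, then $\cK_\ell(D)$ is contractible. Otherwise it is empty.
\end{lemma}

\begin{proof}
For a lifted chord $z$, let $s_z:\tilde S\to\{-1,0,1\}$ record the side of $z$, with value $0$ on $z$. The pseudometric $\frac12\sum_z|s_z(x)-s_z(y)|$ extends $|\cdot|$ to paths with arbitrary ends. It is subadditive under concatenation and additive along geodesics.

Choose an essential geodesic path $\beta$ which minimises $|\beta|$, and then hyperbolic length. It is embedded. Indeed, if $\beta=uwv$ with $w$ a loop at a self-crossing, then $uv$ and $uw^{-1}v$ are shorter in our ordering. They are therefore inessential, and so is $\beta=(uv)(uw^{-1}v)^{-1}(uv)$, a contradiction. So $\cK=\cK_\ell(D)$ is empty if $|\beta|>\ell$. Otherwise $\beta$ is a vertex of $\cK$, which we now assume.

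Let a point $x$ divide $\beta$ into two paths $b,b'$ starting at $x$, with $|b|\le|b'|$. Then
\begin{equation}\label{nearest}
|b|\le|c|\quad\text{for every path $c$ from $x$ to a base point.}
\end{equation}
This is because one of $b^{-1}c$ and $b'^{-1}c$ is essential, so that $|b|+|b'|=|\beta|\le|b'|+|c|$.

Let $F$ be a finite set of vertices of $\cK$, drawn as geodesics. We show that the subcomplex spanned by $F$ is null-homotopic in $\cK$, by induction on the total number of crossings of $F$ with $\beta$. If there are none, the subcomplex lies in the star of $\beta$.

Otherwise consider the first and the last crossing along $\beta$. For at least one of them, say $x\in\alpha\cap\beta$ with $\alpha\in F$, the part $b$ of $\beta$ from $x$ to the adjacent end satisfies $|b|\le|b'|$. No arc of $F$ crosses the interior of $b$. Let $x$ divide $\alpha$ into $c_1,c_2$, both starting at $x$. One of the embedded paths $b^{-1}c_1$ and $b^{-1}c_2$ is essential. Call it $\alpha'$. By \eqref{nearest}, $|\alpha'|\le|c_1|+|c_2|=|\alpha|$, so $\alpha'$ is a vertex of $\cK$.

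After a small push, $\alpha'$ is disjoint from $\alpha$ and from every arc of $F$ disjoint from $\alpha$. It also crosses $\beta$ fewer times than $\alpha$ does. Replacing $\alpha$ by $\alpha'$ therefore defines a simplicial map contiguous to the inclusion, and the induction applies to its image. All homotopy groups of $\cK$ vanish, so $\cK$ is contractible.
\end{proof}

Diagrams which do not fill have infinite stabilisers. As in the work of Magee and Puder on unitary integrals \cite{MP}, we handle them with $L^2$-Euler characteristics. We use two known results.
\begin{itemize}
\item[(a)] If a group has an infinite amenable normal subgroup, all its $L^2$-Betti numbers vanish (\cite{CG}, \cite[Theorem 7.2]{Luck}).
\item[(b)] Let $Y$ be a contractible $G$-CW complex with finitely many free orbits of cells. Suppose that the stabiliser of every other cell is infinite and has vanishing $L^2$-Betti numbers. Then the sum of $(-1)^{\dim}$ over the free orbits equals $\sum_p(-1)^pb_p^{(2)}(G)$ \cite[Theorems 6.54(2) and 6.80(1)]{Luck}.
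\end{itemize}

\begin{proposition}\label{cut}
With $A$ running over the $\Gamma(S)$-orbits of arc systems on $S$,
\[
\sum_A(-1)^{|A|-1}Z[A,\ell]=\sum_Dq^D ,
\]
where $D$ runs over the $\Gamma(S)$-orbits of filling diagrams which some arc crosses at most $\ell$ times.
\end{proposition}

\begin{proof}
By Proposition \ref{glue}, the left side is a sum over the orbits of pairs $(D,A)$ such that $A$ is a simplex of $\cK_\ell(D)$ and $D\cup A$ fills. There are finitely many such orbits at each order in $q$. Let $\Gamma_D$ be the stabiliser of $D$. By Lemma \ref{stab}, $D\cup A$ fills exactly when $A$ has trivial stabiliser in $\Gamma_D$. So the orbit of $D$ contributes $q^D$ times the sum of $(-1)^{\dim A}$ over the free $\Gamma_D$-orbits of simplices of $\cK_\ell(D)$.

We may assume that this complex is nonempty, hence contractible. If $D$ fills, then $\Gamma_D$ is trivial, the complex is finite, and the sum is $1$. If $D$ does not fill, then $\Gamma_D$ and all nontrivial stabilisers of simplices have an infinite cyclic central subgroup, by Lemma \ref{stab}. The sum is then $0$ by (a) and (b).
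\end{proof}

\subsection{Filling the holes}\label{sec:fill}

We prove Theorem \ref{main} by summing over the number of holes. Eynard \cite{E07} uses such a resummation of unmarked holes in a cell decomposition for Kontsevich's integral, where it produces $\kappa$ classes. Here it produces the inverse Hankel matrix.

By definition of the formal integral,
\begin{equation}\label{taylor}
W_{g,n}(a_1,\dots,a_n)=\sum_{m\ge0}\frac1{m!}\,G_{g,n+m}(a_1,\dots,a_n,U,\dots,U).
\end{equation}
In particular $H_\ell=H^0+B$, where $H^0$ is the Gaussian Hankel matrix and
\[
B_{uv}=\sum_{m\ge1}\frac1{m!}\,G_{0,1+m}(uv,U,\dots,U)
\]
is the Gaussian amplitude of a bigon with at least one hole. The matrix $H^0$ is invertible, as we saw in deriving \eqref{Kwick}, and $B$ has entries in $\m$. Hence $H_\ell$ is invertible, with
\begin{equation}\label{neumann}
H_\ell^{-1}=\sum_{r\ge0}(-1)^r\,(H^0)^{-1}\big(B(H^0)^{-1}\big)^r .
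\end{equation}

In \eqref{rec}, substitute \eqref{taylor} for every piece and \eqref{neumann} for every arc. The $r$-th term of \eqref{neumann} replaces an arc by $r+1$ parallel copies. Each copy carries the Gaussian kernel, and consecutive copies are separated by a bigon containing at least one hole. Thus the part of degree $m$ in $U$ is $1/m!$ times a sum over three choices:
\begin{itemize}
\item an element $A\in\mathfrak A_{g,n}$;
\item a number $r_\alpha+1\geq1$ of copies of each $\alpha\in A$;
\item a distribution of $m$ labelled holes among the pieces and the bigons, which leaves no bigon empty.
\end{itemize}

These choices are exactly the $\Gamma(S)$-orbits of arc systems $A^\circ$ on the surface $S$ with $m$ holes. Indeed, when the holes are filled in, the arcs of $A^\circ$ remain essential and fall into parallel families. Two consecutive members of a family are distinct in $S$, so the bigon between them contains a hole. Conversely, the three choices determine the cut surface and its gluing, hence the orbit of $A^\circ$. No two choices are identified, since the stabiliser of $A$ fixes each oriented arc and each piece.

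The sign is $(-1)^{|A|-1+\sum r_\alpha}=(-1)^{|A^\circ|-1}$. Using \eqref{gauss}, we obtain
\[
W^{(\ell)}_{g,n}(a_1,\dots,a_n)=\sum_{m\ge0}\frac1{m!}\sum_{A^\circ}(-1)^{|A^\circ|-1}\,Z[A^\circ,\ell]\big|_{q=0},
\]
where $U$ is inserted on every hole after setting $q=0$. By Proposition \ref{cut}, the inner sum retains from \eqref{taylor} exactly the Wick pairings which some arc crosses at most $\ell$ times. This is the first assertion.

A Feynman graph with $E$ propagators is retained as soon as $\ell\ge2E$. To see this, take a spanning tree of its dual graph. If $n\ge2$, the tree joins two base points. If $n=1$, one of the loops obtained by adding an edge to the tree is nonzero in $H_1(\Sigma)$. In both cases there is an essential path with at most $2E$ crossings, and Lemma \ref{contract} provides an arc. This proves \eqref{limit}.

Finally, each cut raises the total Euler characteristic by one. If the first cut separates $\Sigma$, neither side is a disc. So every piece after the first cut has $\chi>\chi(\Sigma)$. Later cuts preserve this inequality, because every piece has $\chi\le1$. Theorem \ref{main} is proved. \qed

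\subsection{The $q$-Gaussian potential}

In this subsection the couplings are the $q_{ij}$, and $\tau=\tau_q$. For a word $w$ put
\[
\partial_iw=\sum_{w=uX_iv}u\otimes v,\qquad \cD_iw=\sum_{w=uX_iv}vu .
\]
The disc amplitude of an interaction $U$ is the unique solution, with $\tau(1)=1$, of the planar loop equations
\begin{equation}\label{SD}
\tau(\xi_i\,y)=(\tau\otimes\tau)(\partial_iy),\qquad \xi_i=X_i-\cD_iU .
\end{equation}
Uniqueness follows by induction on the order in $\m$ and on the degree. Potentials for $q$-Gaussian laws were constructed analytically in \cite{NZ,MiS}. We give a proof of the formal statement that we need.

\begin{lemma}\label{potential}
There is $U\in\m\cA$, unique up to constants and commutators, for which $\tau_q$ satisfies \eqref{SD}.
\end{lemma}

\begin{proof}
We first show that $(\tau\otimes\tau)(\partial_i\wick y)$ tends to $0$ $\m$-adically as $|y|\to\infty$. For this we work in the Wick basis: a word $y$ in the colours stands for $\wick y$, and juxtaposition means concatenation of words. By (W),
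\[
X_j\cdot y=jy+\nabla_jy,\qquad \nabla_jy=\sum_{r:\,y_r=j}q_{jy_1}\cdots q_{jy_{r-1}}\;y_1\cdots\widehat{y_r}\cdots y_{|y|}.
\]
Fix $i$ and let $T=(1\otimes\tau)\partial_i$. This operator lowers the degree, and $T(X_j\cdot y)=X_j\cdot Ty$ for nonempty $y$. Hence, for such $y$,
\[
\Delta(jy):=T(jy)-j\,Ty=[\nabla_j,T]\,y .
\]

We claim that for every $k$ there is a $c$ such that $\Delta(y)\equiv0$ modulo $\m^k$ for $|y|>c$. The case $k=0$ is trivial. Assume the claim for $k$, so that $T(uz)\equiv u\,Tz$ modulo $\m^k$ whenever $|z|\ge c$. Write $\nabla_j=\nabla_j^0+\nabla_j'$, where $\nabla_j^0$ is the term $r=1$. The operator $\nabla_j'$ has coefficients in $\m$, and modulo $\m^{k+1}$ it acts only on the first $k+1$ letters. Therefore $[\nabla'_j,T]y\equiv0$ modulo $\m^{k+1}$ for $|y|\ge c':=c+k+1$. Directly from the definitions, $[\nabla^0_j,T]y=\nabla_j^0\Delta(y)$. Thus
\[
\Delta(jy)\equiv\nabla^0_j\Delta(y)\pmod{\m^{k+1}}\qquad\text{for }|y|\ge c'.
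\]
Each $\nabla_j^0$ lowers the degree, so $\Delta(y)\equiv0$ modulo $\m^{k+1}$ for $|y|\ge2c'$. This proves the claim. Finally, $(\tau\otimes\tau)(\partial_i\wick y)$ is the coefficient of the empty word in $Ty$, which is also its coefficient in $\Delta(y)$.

We return to ordinary products. By what precedes,
\[
\xi_i=\sum_{|u|=|v|}(\tau\otimes\tau)(\partial_i\wick u)\,P^{-1}(u,v)\,\wick{\bar v}
\]
is an element of $\cA$. It is the unique one which satisfies the first equation in \eqref{SD}, and it equals $X_i$ at $q=0$.

It remains to see that $(\xi_i)$ is a cyclic gradient, for which we use the criterion of \cite{Voi}. For a word $y$ of length $r$, put $f_k=\tau(y_1\cdots y_k)\,\tau(y_{k+1}\cdots y_r)$. Then
\[
\sum_i\tau\big(\xi_i(yX_i-X_iy)\big)=\sum_{k=1}^r(f_{k-1}-f_k)=0 .
\]
So $\Xi=\sum_iX_i\xi_i$ equals $\sum_i\xi_iX_i$, that is, $\Xi$ is invariant under cyclic rotation of words. If $\Xi_r$ is its part of degree $r$, then $V=\sum_r\Xi_r/r$ satisfies $\cD_iV=\xi_i$. Take $U=\frac12\sum_iX_i^2-V$. Uniqueness holds because the $\cD_iU$ determine $U$ up to constants and commutators.
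\end{proof}

Take $m=0$ in Proposition \ref{cut} and let $\ell\to\infty$. There are finitely many orbits of filling diagrams at each order in $q$, so the $Z_{g,n}$ satisfy \eqref{limit}. By Theorem \ref{main}, so do the correlators of the interaction of Lemma \ref{potential}. Both families have disc amplitude $\tau_q$, and they agree by induction on $2g-2+n$. Theorem \ref{chords} is proved. \qed

\section{Examples}

\subsection{The cylinder and the torus}

Repeated indices are summed, as in \eqref{kernel}. The cylinder has two arc systems, with one and two arcs respectively. This gives
\begin{equation}
W^{(\ell)}_{0,2}(a,b)=\tau(a\,e_\mu\,b\,e^\mu)-\tau(a\,e_\mu e_\nu)\,\tau(b\,e^\mu e^\nu).
\end{equation}
For one matrix and $a=b=X$, the right side is $h_{\ell+1}/h_\ell$, where $h_\ell$ is the squared norm of the $\ell$-th monic orthogonal polynomial of $\tau$. In this case Theorem \ref{main} reduces to the theorem of Bouttier and Guitter \cite{BG} relating distances in planar maps to Hankel determinants.

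The torus with one boundary has six arc systems:
\begin{equation}
\begin{aligned}
W^{(\ell)}_{1,1}(a)={}&W_{0,2}(a e_\kappa,e^\kappa)-\tau(a e_\kappa e_\lambda)\,W_{0,2}(e^\kappa,e^\lambda)-\tau(a e_\kappa e_\lambda e^\kappa e^\lambda)\\
&+\tau(a e_\kappa e_\lambda e_\mu)\,\tau(e^\kappa e^\lambda e^\mu)+\tau(a e_\kappa e_\lambda)\,\tau(e^\kappa e_\mu e^\lambda e^\mu)\\
&-\tau(a e_\kappa e_\lambda)\,\tau(e^\kappa e_\mu e_\nu)\,\tau(e^\lambda e^\mu e^\nu).
\end{aligned}
\end{equation}
As a check, take one Gaussian matrix and $K_1=1\otimes1+X\otimes X$. We find
\begin{align*}
W^{(1)}_{1,1}(X^4)&=10-5-26+17+19-14=1,\\
W^{(1)}_{1,1}(X^6)&=35-14-75+47+52-38=7 .
\end{align*}
There is one pairing of genus one on four letters. There are ten on six letters, and exactly seven of them have an arc crossing a single propagator.

\subsection{Specialisation to the double trumpet with matter}

Consider the model of Theorem \ref{chords}, with all boundary letters of colour $1$, and put $q=q_{11}$. On a surface other than the disc, call a diagram \emph{reduced} if none of its paths is homotopic into the boundary. Let $R_{g,n}(b_1,\dots,b_n)$ be the sum of $q^D$ over the orbits of reduced filling diagrams with $b_i\geq1$ letters on the $i$-th circle.

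Deleting the paths homotopic into the boundary turns a filling diagram into a reduced one. The crossings of the deleted paths depend only on the positions of the ends along the lifted boundary. So the ways of going from $k$ letters to $b$ letters on one circle have a total weight $c(k,b)\in\mathbb Z[[q]]$ which does not depend on the surface or on the reduced diagram. Since $c(k,k)=1$, the relations $X_1^k=\sum_{b=1}^kc(k,b)\,C_b$ define monic polynomials $C_b$. Theorem \ref{chords} gives
\begin{equation}\label{reduced}
W_{g,n}(C_{b_1},\dots,C_{b_n})=R_{g,n}(b_1,\dots,b_n).
\end{equation}

On the cylinder, the $b$ paths of a reduced diagram form an extended affine permutation, whose length is their number of crossings. Modulo the Dehn twist this leaves $b$ copies of the affine symmetric group, which has Poincar\'e series $(1-q^b)/(1-q)^b$ \cite{Bott}. The closed chords form an arbitrary word of colours, and each of them crosses all $b$ paths. Hence
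\begin{equation}\label{dt}
R_{0,2}(b,b')=\delta_{b,b'}\,\frac{b}{(1-q)^b}\cdot\frac{1-q^b}{1-\sum_jq_{1j}^{\,b}} .
\end{equation}
For $d=2$, $q_{12}=q^\Delta$ and $q^b=e^{-L}$, the last factor is
\[
\frac{1-e^{-L}}{1-e^{-L}-e^{-\Delta L}} .
\]
This recovers the Hagedorn partition function of \cite{JKMS}. Its authors asked for an independently defined bulk theory which reproduces it. The sum over filling chord diagrams is such a theory, and it agrees with the matrix model on every surface.

\subsection{Specialisation to discrete Weil--Petersson volumes}

Let $d=1$, and put $\hat T_b=2T_b(X\sqrt{1-q}/2)$, where $T_b$ is the Chebyshev polynomial. Okuyama's discrete volumes \cite{Oku} are given by
\[
W_{g,n}(\hat T_{b_1},\dots,\hat T_{b_n})=b_1\cdots b_n\,N_{g,n}(b_1,\dots,b_n),
\]
with $N_{0,2}(b,b')=\delta_{b,b'}/b$. After rescaling, they tend to the Weil--Petersson volumes as $q\to1$ \cite{GMM,DN}. Okuyama asked for a counting interpretation. The one in \cite{GMM} weights ribbon graphs by the coefficients of the potential, which have both signs. Theorem \ref{chords} gives a positive one.

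By \eqref{dt}, the $C_b$ and the $(1-q)^{-b/2}\hat T_b$ are two families of monic polynomials, orthogonal for $W_{0,2}$ and with invertible norms. They therefore agree up to additive constants, and \eqref{reduced} becomes:

\begin{corollary}
For $2g-2+n>0$, the generating function of reduced filling diagrams, counted by their number of crossings, is
\[
R_{g,n}(b_1,\dots,b_n)=N_{g,n}(b_1,\dots,b_n)\prod_{i=1}^n\frac{b_i}{(1-q)^{b_i/2}} .
\]
\end{corollary}

For instance, the value of $N_{1,1}$ in \cite{Oku} gives
\[
R_{1,1}(2)=\frac{\sum_{k\ge1}q^k(1-q^k)^{-2}}{(1-q)\prod_{k\ge1}(1-q^k)^3}=q+7q^2+\cdots .
\]
The diagram with one crossing is a simple arc with a dual closed curve. Of the seven diagrams with two crossings, three have a simple path, two have a path with one self-crossing, and two consist of a path alone.

\section{Other properties}

\begin{itemize}
\item \emph{Convergence.} Let $U=\sum_jt_jw_j$, with words $w_j$ of length at most $\delta$, and let the $a_i$ be words. All the series $W_{g,n}$ converge absolutely on a common polydisc $|t_j|\le r$, because there are $O_g(13^E)$ rooted maps of genus $g$ with $E$ edges \cite{BC}. Take any such $r$. A graph missing from $W^{(\ell)}_{g,n}$ has more than $\ell/2$ propagators, so for $|t_j|\le\theta r$ with $0<\theta<1$,
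\[
\big|W_{g,n}-W_{g,n}^{(\ell)}\big|=O(\theta^{\ell/\delta}).
\]
After multiplication by a power of $\det H_\ell$, formula \eqref{rec} is a polynomial identity between convergent series. It therefore holds numerically wherever $\det H_\ell\ne0$.

\item \emph{Short loops.} For nonnegative $t_j$, the sequence $W^{(\ell)}_{g,n}$ is nondecreasing in $\ell$. The ratio $W^{(\ell)}_{g,n}/W_{g,n}$ is the exact distribution function of the length of a shortest essential path between the roots of a random coloured map of genus $g$.

\item \emph{Ribbon graphs.} Iterating \eqref{limit} until all pieces are discs expresses $W_{g,n}$ as an iterated limit of finite signed sums over ribbon graphs. Each vertex carries $\tau$, and each edge carries a kernel \eqref{kernel}.

\item \emph{Free energies.} They follow by integrating $\partial F_g/\partial t_j=W_{g,1}(\partial U/\partial t_j)$.
\end{itemize}

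\section{Conclusion}

The disc amplitude determines the whole genus expansion of every single-trace hermitian multi-matrix model, through one universal formula. Conversely, any family of amplitudes which satisfies \eqref{limit}, and whose disc amplitude comes from such a model, is the genus expansion of that model. This is how we identified the chord rules of double-scaled SYK without computing the potential.

Our results concern formal series and their domain of absolute convergence. We have not treated multi-cut phases, nor the double-scaling limit in which \cite{JKMS} expect the matter determinant of JT gravity to appear. Since \eqref{rec} makes sense for any trace with invertible Hankel matrices, it is natural to ask whether the limit \eqref{limit} remains valid at strong coupling.

\end{document}
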